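# Random Rational Surfaces over Finite Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each $n\ge 19$, almost all blowings up of the projective plane at $n$ points with coordinates in a large finite field are shown to be isomorphic to one another. This remains true when $n-18$ of the points are prescribed arbitrarily. Thus the one surface so obtained dominates every blowing up of the plane at $n-18$ distinct rational points. There is no restriction on the characteristic. Applications concern Cremona transformations of point sets and the failure of bounded negativity.

## I. Introduction

The linear systems on a blowing up of $\mathbf P^2$ depend on the position of the points blown up, and two kinds of position have been studied most. When the surface is anticanonical, Harbourne [H2] determines the dimension and base locus of every numerically effective system. When the points are very general, the answer is predicted by the Segre–Harbourne–Gimigliano–Hirschowitz conjecture, of which one consequence, Nagata's inequality, has recently been proved [O], [Te]. Over a finite field $\mathbf F_q$ the natural substitute for very general points is random points. Since $n$ points have $2n-8$ moduli, one might expect to meet about $q^{2n-8}$ surfaces in this way. We show that for $n\ge19$ one meets essentially a single surface, and that it dominates all the special surfaces obtained from $n-18$ distinct rational points.

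Isomorphisms between blowings up of the plane come from the Cremona action of a Weyl group on point sets [DO]. Over $\mathbf C$, therefore, an isomorphism class accounts for only countably many projective equivalence classes, and a very general blowing up at nine or more points has no nontrivial automorphisms [Hi]. Special point sets can have large automorphism groups [H1], [CaD], and the elliptic fibrations defined by nine points over a finite field are used in [To]. Permutations of $\mathbf P^2(\mathbf F_q)$ induced by Cremona transformations are studied in [Ca], with no bound on the number of base points. The earlier result closest in kind to ours is that of Bourgain, Gamburd and Sarnak [BGS], who produce a giant orbit on the Markoff surface modulo $p$ by moving alternately along the fibers of several fibrations. We borrow that idea. Our fibers, however, typically have degree comparable to $q$, so Weil's bounds cannot be used to make them meet.

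Section II treats blowings up at nine points, together with the counting lemmas we need. The main result, Theorem III.1, is in Section III. It says that an automorphism of a random blowing up at eighteen points carries any given tuple of points to any other.

Write $P=\mathbf P^2(\mathbf F_q)$, and let $X_w$ be the blowing up of $\mathbf P^2$ at a tuple $w$ of distinct points of $P$. Isomorphisms and automorphisms are defined over $\mathbf F_q$. Random elements of finite sets are uniform and independent, and all limits are taken as $q\to\infty$ through arbitrary prime powers. Theorem III.1 has the following consequence.

**Theorem I.1.** *Fix $n\ge19$. For all large $q$ there is a blowing up $S_{n,q}$ of $\mathbf P^2$ at $n$ distinct points of $P$, and there are numbers $\varepsilon_n(q)\to0$, such that:*

*(a) $X_x\cong S_{n,q}$ for all but a proportion $\varepsilon_n(q)$ of the tuples $x\in P^n$;*

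*(b) for every tuple $w$ of $n-18$ distinct points of $P$, we have $X_{(y,w)}\cong S_{n,q}$ for all but a proportion $\varepsilon_n(q)$ of the tuples $y\in P^{18}$.*

The proof comes at the end of Section III; here is its outline. Over a finite field, nine points on a smooth cubic always define an elliptic fibration. If its fibers are irreducible, $\mathbf Z^8$ acts on the surface by translations. The numbers of rational points on two random fibers are nearly coprime, so we can slide one point along its fiber while holding several others fixed. A second set of nine points gives a second way to slide. We show that three slides reach almost every point, by averaging over projective translates of the second set. Finally, the fibers for a random set of nine points may well be reducible, but a Cremona transformation of bounded degree usually repairs this.

By (a), the monoid of effective classes and the dimensions of all complete linear systems are almost surely the same, up to an isometry of Picard lattices. By (b), these dimensions include the Hilbert function of every fat point scheme supported at $n-18$ rational points. In particular, the counterexamples to bounded negativity in [CDB] occur inside random surfaces (Corollary III.3). The paper does not settle the conjecture on very general points, nor bounded negativity in characteristic $0$, and it leaves Theorem I.1(a) open for $10\le n\le18$.

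## II. Results on nine points

Put $N=\#P=q^2+q+1$ and $G=\mathrm{PGL}_3(\mathbf F_q)$. We regard a point of $P$ not in $w$ as a point of $X_w$. Irreducibility is always geometric.

We use the Lang–Weil estimate [LW] in the following form: an irreducible variety of dimension $k$ over $\mathbf F_q$ has $q^k(1+O(q^{-1/2}))$ rational points. The constant depends only on the number of variables and the number and degrees of the equations and inequations defining it.

We begin with a standard fact about elliptic curves.

**Lemma II.1.** *Each of the following subsets of $\mathbf F_q$ has $O(q^{1/2}\log^2q)$ elements, with an absolute constant:*

*(a) the $j$-invariants of the elliptic curves over $\mathbf F_q$ with a given number of rational points;*

*(b) the $j$-invariants of the elliptic curves over $\mathbf F_q$ which are isogenous over $\overline{\mathbf F}_q$ to a curve of invariant $0$ or $1728$.*

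*Proof.* (a) By [Sc, Theorem 4.6], the number of isomorphism classes with a given number of points is either $O(q^{1/2})$ or a Kronecker class number $H(D)$ with $|D|\le4q$. By [Le, Proposition 1.8], $H(D)=O(|D|^{1/2}\log^2|D|)$.

(b) Fix $E_0$ over $\mathbf F_q$ of invariant $0$ or $1728$. If $E$ is isogenous to $E_0$ over $\mathbf F_{q^m}$, then suitable Frobenius eigenvalues $\gamma$ of $E$ and $\gamma_0$ of $E_0$ satisfy $\gamma^m=\gamma_0^m$. Thus $\gamma/\gamma_0$ is a root of unity of degree at most $4$ over $\mathbf Q$. This leaves $O(1)$ possibilities for $\#E(\mathbf F_q)$, and (a) applies. ∎

Let $U\subset(\mathbf P^2)^9$ be the open set of tuples of distinct points which lie on exactly one cubic, that cubic being smooth. For $u\in U(\mathbf F_q)$, let $K$ be the canonical class of $X_u$ and let $C\in|-K|$ be the proper transform of the cubic. Put $E=\mathrm{Pic}^0(C)$ and $\nu=\mathcal O_C(C)\in E(\mathbf F_q)$. Nine distinct points of a smooth cubic form a point of $U$ precisely when $\nu\ne0$.

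Let $h,e_1,\dots,e_9$ be the usual basis of $\mathrm{Pic}(X_u)$. The lattice $K^\perp/\mathbf ZK$ is the negative definite lattice $E_8$. Its roots are represented, up to sign, by the set $\mathcal R$ of the $120$ classes $e_i-e_j$ ($i<j$) and $h-e_i-e_j-e_k$ ($i<j<k$).

Call $u\in U(\mathbf F_q)$ *good* if, over $\overline{\mathbf F}_q$, the surface $X_u$ has no $(-2)$-curve and $E$ is not isogenous to a curve of invariant $0$ or $1728$. Whether a tuple of nine distinct points is good depends only on the isomorphism class of its blowing up.

The next lemma belongs to the classical theory of Halphen surfaces; compare [CaD].

**Lemma II.2.** *Let $u$ be good and $X=X_u$. There is a relatively minimal elliptic fibration $\pi:X\to\mathbf P^1$ over $\mathbf F_q$ with the following properties.*

*(a) All fibers are irreducible, and at most $13$ are not smooth. The $j$-invariant of the fibers is a nonconstant function of degree at most $12$.*

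*(b) For each $\alpha\in K^\perp$ there is an automorphism $\tau_\alpha$ of $X$ which acts on every smooth fiber $F$ as translation by $\alpha|_F\in\mathrm{Pic}^0(F)$.*

*(c) If $\alpha\in K^\perp\setminus\mathbf ZK$, then $\alpha|_F$ is trivial for at most $|\alpha^2|/2$ smooth fibers $F$.*

*Proof.* Let $m$ be the order of $\nu$. The sequences
$$0\to\mathcal O_X((i-1)C)\to\mathcal O_X(iC)\to\mathcal O_C(iC)\to0$$
show that $h^0(iC)=1$ and $h^1(iC)=0$ for $0\le i<m$, and that $|mC|$ is a base point free pencil. Its general member is integral by [H2, Theorem III.1(c)], of arithmetic genus $1$. Let $\pi$ be the morphism it defines.

(a) We work over $\overline{\mathbf F}_q$. A component of a reducible fiber would be a $(-2)$-curve, by adjunction. So all fibers are irreducible, $\pi$ is relatively minimal, and every vertical curve has class in $\mathbf ZK$. Since $h^0(iC)=1$ for $i<m$, the only multiple fiber is $mC$.

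Suppose that $B\to\mathbf P^1$ is a finite morphism of smooth curves, that $E_0$ is a smooth projective curve, and that $B\times E_0\dashrightarrow X$ is a dominant rational map over $\mathbf P^1$. Resolving this map adds only rational curves, so $C$ is dominated by a copy of $E_0$. If the generic fiber of $\pi$ were not smooth, we could take $E_0=\mathbf P^1$, which is absurd. Hence $\pi$ is elliptic.

If $j$ were constant, we could take $E_0$ elliptic with that invariant. Then $E_0$ is isogenous to $E$, so $j\ne0,1728$. The Jacobian $J$ of the generic fiber is therefore a quadratic twist of $E_0$. Such a twist has the same $2$-torsion points as $E_0$, and $E_0$ has a point of order $2$ (in characteristic $2$ because $j\ne0$). But by Tsen's theorem $J(\overline{\mathbf F}_q(t))$ is the group of degree $0$ line bundles on the generic fiber. That group is $K^\perp/\mathbf ZK$, which is torsion free. So $j$ is nonconstant.

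The Jacobian fibration of a rational elliptic surface is again rational [CoD, §5.6], so it has a Weierstrass model with discriminant of degree $12$. This bounds by $12$ both the degree of $j$ and the number of singular fibers other than $mC$.

(b) Over the complement of the nonsmooth fibers, $X$ is a torsor under its relative $\mathrm{Pic}^0$, of which $\alpha$ gives a section defined over $\mathbf F_q$. Translation by this section extends to $X$ by the uniqueness of relatively minimal models.

(c) On the generic fiber $\alpha$ is nontrivial of degree $0$. Hence $\pi_*\mathcal O_X(\alpha)=0$, and $R^1\pi_*\mathcal O_X(\alpha)$ has finite length, equal to $-\chi(\mathcal O_X(\alpha))=|\alpha^2|/2-1$. Its support contains the image of every smooth fiber on which $\alpha$ is trivial. ∎

From now on put
$$\lambda=(\log q)^4,\qquad s=\lfloor q^{0.7}\rfloor,\qquad \mu=s^3/N .$$
Note that $s=o(q)$ and $\mu\to\infty$.

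For $u$ good and $a\in P$ not in $u$, let $F_a$ be the fiber of $\pi$ through $a$. Call $a,b\in P$ *$u$-coprime* if neither is in $u$, both $F_a$ and $F_b$ are smooth, and no prime greater than $\lambda$ divides both $\#F_a(\mathbf F_q)$ and $\#F_b(\mathbf F_q)$.

**Lemma II.3.** *The following hold uniformly for good $u$.*

*(a) All but $o(N^2)$ pairs of points of $P$ are $u$-coprime.*

*(b) There is a family $\mathcal B_u$ of disjoint $s$-element subsets of $P\setminus u$, called blocks, which covers all but $o(N)$ points and has this property. If $a$ and $a'$ lie in one block, and $a$ is $u$-coprime to each of $b_1,\dots,b_k$, then some automorphism of $X_u$ fixes every $b_i$ and takes $a$ to $a'$.*

*Moreover, the families can be chosen so that $\mathcal B_{gu}=g\mathcal B_u$ for all $g\in G$.*

*Proof.* The support of each fiber is an integral curve of arithmetic genus $1$, so it has at most $2q$ rational points for large $q$. Thus a random $a\in P$ lies on a given fiber with probability at most $2/q$, and we may ignore the nonsmooth fibers.

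An integer $e\ge1$ has at most $4q^{1/2}/e+1$ multiples in the Hasse interval. By Lemmas II.1(a) and II.2(a), each of them is the number of points of $O(q^{1/2}\log^2q)$ smooth fibers. Hence
$$\mathrm{Prob}\big(F_a\text{ is smooth and } e\mid\#F_a(\mathbf F_q)\big)=O\big((e^{-1}+q^{-1/2})\log^2q\big).\tag{1}$$

(a) Fix $b$ on a smooth fiber. The integer $\#F_b(\mathbf F_q)$ has $O(\log q)$ prime factors. By (1), the probability that one of those exceeding $\lambda$ divides $\#F_a(\mathbf F_q)$ is $O(1/\log q)$.

(b) For a smooth fiber $F$ over a rational point, let $I_F$ be the image of $K^\perp$ in $\mathrm{Pic}^0(F)(\mathbf F_q)$. Let $H_F$ be the product of the Sylow subgroups of $I_F$ for the primes greater than $\lambda$. We claim that $\#H_{F_a}\ge q^{0.75}$ with probability $1-o(1)$.

First we bound $I_F$ from below, by a counting argument of Gupta and Murty [GM]. Fix $\alpha_1,\dots,\alpha_8\in K^\perp$ giving a basis of $K^\perp/\mathbf ZK$, and let $R=\lceil q^{0.78/8}\rceil$. Suppose $\#I_F\le q^{0.78}$. By the pigeonhole principle, some $\alpha=\sum c_i\alpha_i\ne0$ with all $|c_i|\le R$ is trivial on $F$. There are $O(R^8)$ such $\alpha$, each with $|\alpha^2|=O(R^2)$. By Lemma II.2(c), this accounts for $O(R^{10})=O(q^{0.975})$ fibers. So $\#I_{F_a}>q^{0.78}$ with probability $1-o(1)$.

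Next we bound the contribution of small primes. Put $x=q^{0.03}$, and call an integer *small-primed* if its prime factors are at most $\lambda$. If $\#F_a(\mathbf F_q)$ has a small-primed divisor greater than $x$, it has one, $e$, with $x<e\le\lambda x<q^{1/2}$. Summing over such $e$,
$$\sum e^{-1}\le x^{-1/8}\prod_{\ell\le\lambda\ \mathrm{prime}}(1-\ell^{-7/8})^{-1}\le x^{-1/8}\exp\big(O(\lambda^{1/8})\big).$$
Since $\lambda^{1/8}=\sqrt{\log q}$, (1) shows that this event has probability $o(1)$. The claim follows.

For each $F$ with $\#H_F\ge q^{0.75}$, divide $F(\mathbf F_q)$ into orbits of $H_F$. Remove the points on the nine exceptional curves, and cut what remains of each orbit into sets of size $s$, discarding fewer than $s$ points. These sets are the blocks. There are $O(N/q^{0.75})$ orbits, so only $o(N)$ points are lost.

Now let $a,a',b_1,\dots,b_k$ be as in the statement, with $F=F_a$. The integer $M=\prod_i\#F_{b_i}(\mathbf F_q)$ is prime to $\#H_F$. So $a'-a=(M\beta)|_F$ for some $\beta\in K^\perp$. Then $\tau_{M\beta}$ takes $a$ to $a'$ and is the identity on every $F_{b_i}$.

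Finally, a good tuple has no three collinear points, so $G$ acts freely on good tuples. We choose $\mathcal B_u$ for one $u$ in each orbit and transport it by $G$. ∎

We must also produce good tuples. The idea is to force $\nu$ into a subgroup of large index in $E(\mathbf F_q)$, which is then unlikely to contain the restriction of a root.

For a Cremona transformation $\phi$ and $v\in P^9$, we write $\phi(v)$ for the image tuple, considered defined when $\phi$ is a local isomorphism at each point of $v$. A function evaluated at an undefined tuple is taken to be $0$. Expectation is denoted $\mathbf E$.

**Lemma II.4.** *Fix an odd prime $\ell$, and let $q$ be prime to $\ell$. There is a function $f:P^9\to\{0,1,\dots,\ell^3\}$ such that, for random $v$:*

*(a) $\mathbf E\,f(v)=1+o(1)$;*

*(b) the tuples which are not good contribute at most $120/\ell+o(1)$ to $\mathbf E\,f(v)$;*

*(c) for each fixed $d\ge2$, we have $\mathbf E\,f(v)f(\phi(v))=1+o(1)$, uniformly for Cremona transformations $\phi$ of degree $d$ over $\mathbf F_q$.*

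*Proof.* Let $T$ parametrize pairs consisting of a smooth plane cubic $C$ and a surjection $\chi:E[\ell]\to\mathbf Z/\ell$, where $E=\mathrm{Pic}^0(C)$. This is a finite étale cover of the space of smooth cubics. It is irreducible, because the geometric monodromy group of $E[\ell]$ is $\mathrm{SL}_2(\mathbf Z/\ell)$ in every characteristic other than $\ell$ [I].

Put $E'=E/\ker\chi$. Multiplication by $\ell$ on $E$ induces an étale isogeny $\psi:E'\to E$ whose kernel is the constant group $\mathbf Z/\ell$.

Let $\overline Y$ parametrize the data
$$(C,\chi)\in T,\qquad \nu'\in E',\qquad v_1,\dots,v_9\in C,$$
subject to $\mathcal O_C(3)(-\sum v_i)=\psi(\nu')$. It is smooth and proper over $T$ with fibers $E'\times C^8$, so it is irreducible of dimension $18$. Its open subset $Y$ where $v\in U$ is a finite étale cover of $U$, of degree $(\ell^2-1)\ell$. Let $f(v)$ be the number of rational points of $Y$ above $v$.

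(a) This is the Lang–Weil estimate for $Y$.

(b) The invariant $j(E)$ is a nonconstant rational function of $v$ of bounded degree. So it takes each value with probability $O(1/q)$. By Lemma II.1(b), the isogeny condition in the definition of a good tuple fails with probability $o(1)$.

Suppose instead that $X_v$ has a $(-2)$-curve. Its class is $\pm\alpha$ modulo $K$ for some $\alpha\in\mathcal R$, and the curve is disjoint from $C$. Thus $\alpha|_C$ is a multiple of $\nu$. At any rational point of $Y$ above $v$ we therefore have
$$\alpha|_C\in\psi(E'(\mathbf F_q)).\tag{2}$$
This subgroup has index $\ell$ in $E(\mathbf F_q)$, since $\#E'(\mathbf F_q)=\#E(\mathbf F_q)$ and the kernel of $\psi$ consists of rational points.

Fix rational $(C,\chi,\nu')$. Among the tuples $v$ completing these data, any three of the $v_i$ are independent and uniform in $C(\mathbf F_q)$. So $\alpha|_C$ is uniform in $E(\mathbf F_q)$. Hence, for each $\alpha$, (2) holds at exactly $\#\overline Y(\mathbf F_q)/\ell=(1+o(1))N^9/\ell$ rational points of $\overline Y$. Summing over $\mathcal R$ gives (b).

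(c) Work over $\overline{\mathbf F}_q$. Let $V=(\mathbf P^2)^9$, and let $\Phi:V\dashrightarrow V$ act by $\phi$ on each factor. By the Lang–Weil estimate, it suffices to prove that the fiber product of $Y$ and $\Phi^*Y$ is irreducible, over the open set where $\Phi$ is a local isomorphism and both are finite étale.

Let $D_1,\dots,D_k$ be the prime divisors in $V\setminus U$. Because $U$ is invariant under $\mathrm{PGL}_3$, its complement contains no set of the form $\mathrm{pr}_i^{-1}(\text{point})$. In particular no $D_a$ has the form $\mathrm{pr}_i^{-1}(\text{curve})$.

A prime divisor contracted by $\Phi$ has the form $\mathrm{pr}_i^{-1}(\text{curve})$ and dominates some $\mathrm{pr}_i^{-1}(\text{point})$. Its generic point is therefore mapped into $U$. It follows that $\Phi^*Y$ is unramified in codimension $1$ away from the proper transforms $D_a'$ of the $D_a$. It also follows that $D'_a$ is the full pullback of $D_a$, so its multidegree is $d$ times that of $D_a$.

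The same applies to $\Phi^{-1}$, since $\phi^{-1}$ also has degree $d$. An equality $D_a'=D_b$ would thus make each of the multidegrees of $D_a$ and $D_b$ equal to $d$ times the other, which is impossible.

So no prime divisor of $V$ ramifies in the Galois closures of both $Y$ and $\Phi^*Y$. The intersection of these two Galois extensions is then unramified in codimension $1$. By purity of the branch locus and the simple connectedness of $V$, it is trivial. The extensions are therefore linearly disjoint, and the fiber product is irreducible. ∎

**Corollary II.5.** *For every $\epsilon>0$ there is an integer $M=M(\epsilon)$ with the following property. Let $\phi_1,\dots,\phi_M$ be Cremona transformations over $\mathbf F_q$ whose degrees are distinct and bounded independently of $q$. Then, for random $v\in P^9$, some $\phi_i(v)$ is defined and good with probability at least $1-\epsilon-o(1)$, uniformly in the $\phi_i$.*

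*Proof.* Choose two odd primes greater than $480/\epsilon$, and let $\ell$ be one of them not dividing $q$. Take $M>8\ell^3/\epsilon$ for both choices of $\ell$. Put $S=\sum_if(\phi_i(v))$.

A Cremona transformation of bounded degree induces a bijection between subsets of $P^9$ of density $1-O(1/q)$. For $i\ne j$, the transformation $\phi_j\phi_i^{-1}$ has bounded degree and is not linear. So Lemma II.4(a) and (c) give
$$\mathbf E\,S=M+o(1),\qquad \mathbf E\,S^2\le M\ell^3+M(M-1)+o(1).$$
By Chebyshev's inequality, $S<M/2$ with probability at most $4\ell^3/M+o(1)\le\epsilon/2+o(1)$.

Let $S'$ be the sum of the terms of $S$ for which $\phi_i(v)$ is not good. By Lemma II.4(b) and Markov's inequality, $S'\ge M/2$ with probability at most $240/\ell+o(1)\le\epsilon/2+o(1)$. Outside these two events $S>S'$, so some $\phi_i(v)$ is good. ∎

The last lemma of this section takes the place of Weil's bounds. It uses nothing about the blocks except their size.

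**Lemma II.6.** *Let $\mathcal B$ and $\mathcal B'$ be families of disjoint $s$-element subsets of $P$, each covering all but $o(N)$ points. For $g\in G$ and $z,z'\in P$, call a pair $(b,c)$ of distinct points a bridge if*

- *$z$ and $b$ lie in one block of $\mathcal B$,*
- *$b$ and $c$ lie in one block of $g\mathcal B'$, and*
- *$c$ and $z'$ lie in one block of $\mathcal B$.*

*For random $(g,z,z')$ there are at least $\mu/2$ bridges, with probability $1-o(1)$.*

*Proof.* Call $(b,c)$ *simple* if $b$ and $c$ lie in different blocks $B$ and $B'$ of $\mathcal B$, and the line through them contains no other point of $B\cup B'$. The lines joining $b$ to the other points of its block cover at most $s(q+1)=o(N)$ points. So all but $o(N^2)$ pairs are simple. By Markov's inequality, with probability $1-o(1)$ the points $z$ and $z'$ lie in different blocks $B$ and $B'$ such that $(1-o(1))s^2$ pairs in $B\times B'$ are simple. Fix such $z,z'$, and let $Z$ be the number of simple bridges, as a function of $g$.

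There are $(1-o(1))Ns$ ordered pairs of distinct points in a common block of $\mathcal B'$. Since $G$ is doubly transitive, a given pair in $B\times B'$ is a bridge with probability $(1-o(1))s/N$. Hence $\mathbf E\,Z=(1-o(1))\mu$.

Now take two different simple pairs in $B\times B'$. If they share a point, they form a noncollinear triple. The group $G$ is transitive on the $(1-o(1))N^3$ noncollinear triples, and at most $Ns^2$ of these lie in one block of $\mathcal B'$.

If they share no point, then no three of the four points are collinear, because any three include one of the two simple pairs. The group $G$ is transitive on the $(1-o(1))N^4$ such quadruples. At most $(Ns)^2$ of them consist of two pairs each lying in a block of $\mathcal B'$.

In either case, both pairs are bridges with probability at most $(1+o(1))(s/N)^2$. Therefore $\mathbf E\,Z^2\le\mathbf E\,Z+(1+o(1))\mu^2$. As $\mu\to\infty$, the variance of $Z$ is $o(\mu^2)$, and Chebyshev's inequality gives the result. ∎

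## III. Results on eighteen or more points

We now combine two sets of nine points. The resulting automorphism group moves further points as freely as one could ask: eighteen points suffice for any number of them, once $q$ is large.

**Theorem III.1.** *Fix $r\ge1$. There are numbers $\delta_r(q)\to0$ with the following property. Let $w$ and $w'$ be any two $r$-tuples of distinct points of $P$. For all but a proportion $\delta_r(q)$ of the tuples $y\in P^{18}$, the points of $y$ are distinct and lie outside $w\cup w'$, and $X_y$ has an automorphism taking $w_i$ to $w_i'$ for every $i$.*

The proof follows two lemmas below. First we record a consequence in which no probability appears.

**Corollary III.2.** *For every $r$, any $r$-tuple of distinct points of $\mathbf P^2(\overline{\mathbf F}_p)$ can be carried to any other by a Cremona transformation which is a local isomorphism at each of the points and has at most $18$ base points, infinitely near ones included.*

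*Proof.* Apply Theorem III.1 over a sufficiently large finite field containing the coordinates of all the points. An automorphism of $X_y$ gives a Cremona transformation which is resolved by blowing up $y$. ∎

Over an uncountable algebraically closed field this fails for $r\ge23$. Indeed, the transformations in question form countably many families of dimension at most $44$.

The bounded negativity conjecture asserts that the self-intersections of integral curves on a smooth projective complex surface are bounded below [BH]. In positive characteristic, Cheng and van Dobben de Bruyn [CDB] gave rational counterexamples, by blowing up very special points. The next corollary, proved at the end of the section, shows that such behavior is typical.

**Corollary III.3.** *Fix $m\ge4$ and $n\ge m^2+18$, and let $q\to\infty$ with $q\equiv1\pmod m$. For all but a proportion $o(1)$ of the tuples $x\in P^n$, the surface $X_x$ contains smooth rational curves of arbitrarily negative self-intersection. For example, this holds for $n\ge34$ and $q\equiv1\pmod4$.*

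The following lemma moves one point while fixing $r$ others. Its hypothesis involves the fixed points one at a time, which is what will allow them to be in special position.

**Lemma III.4.** *Fix $r\ge1$. There is a $G$-invariant set $\mathcal E\subset P^{21}$ of density $o(1)$ with the following property. Let $u,v\in P^9$ be good, and let $z,z',w_1,\dots,w_r\in P$ satisfy $(u,v,z,z',w_i)\notin\mathcal E$ for each $i$. Then $X_{(u,v)}$ has an automorphism fixing every $w_i$ and taking $z$ to $z'$.*

*Proof.* For good $u$ and $v$, define bridges from $z$ to $z'$ as in Lemma II.6, with $\mathcal B_u$ and $\mathcal B_v$ in place of $\mathcal B$ and $g\mathcal B'$. For $a\in P$, say that $a$ *spoils* the bridge $(b,c)$ if $b$ and $a$ are not $v$-coprime.

Let $\mathcal E$ consist of the tuples $(u,v,z,z',w)$, with $u$ and $v$ good and $w\in P$, for which one of the following fails:

1. The $21$ points are distinct.
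2. Both $z$ and $z'$ are $u$-coprime to each of $v_1,\dots,v_9,w$.
3. There are at least $\mu/2$ bridges.
4. Each of $u_1,\dots,u_9,w$ spoils fewer than $\mu/(2r+18)$ bridges.

This set is $G$-invariant. We check that the failure of each condition has density $o(1)$ in $P^{21}$. For 1 this is clear. For 2, fix $u$ and apply Lemma II.3(a). For 3, fix $u$, let $v$ range over one $G$-orbit, and apply Lemma II.6, using $\mathcal B_{gv}=g\mathcal B_v$.

For 4, let $\rho(v,a)$ be the proportion of points $b\in P$ which are not $v$-coprime to $a$. Given $u$, $v$ and $b$, there are at most $s$ choices for each of $z$, $c$ and $z'$ making $(b,c)$ a bridge. So the number of bridges spoiled by $a$, averaged over $(z,z')$, is at most
$$\rho(v,a)N\cdot s^3/N^2=\rho(v,a)\mu .$$
By Markov's inequality, condition 4 fails for $a$ at a proportion at most $(2r+18)\rho(v,a)$ of the pairs $(z,z')$. This bound makes sense whether or not $u$ is good, so we may average it over all $(u,w)\in P^{10}$. Then $a$ is uniform in $P$, and the average is $o(1)$ by Lemma II.3(a).

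Now assume the hypothesis of the lemma. By 3 and 4, some bridge $(b,c)$ is spoiled by none of the $r+9$ points $u_1,\dots,u_9,w_1,\dots,w_r$. By Lemma II.3(b) and 2, there are automorphisms

- $\sigma_1$ of $X_u$, fixing all $v_j$ and $w_i$, with $\sigma_1(z)=b$;
- $\sigma_2$ of $X_v$, fixing all $u_j$ and $w_i$, with $\sigma_2(b)=c$;
- $\sigma_3$ of $X_u$, fixing all $v_j$ and $w_i$, with $\sigma_3(z')=c$.

Each fixes the other nine centers, so it lifts to $X_{(u,v)}$. The automorphism $\sigma_3^{-1}\sigma_2\sigma_1$ is the one required. ∎

To remove the assumption that $u$ and $v$ are good, we change the way the surface is blown down.

Consider a tuple $x\in P^m$, with $m\ge9$ fixed, having no three points collinear. Given distinct indices $i,j,k,l$, choose coordinates in which $x_i,x_j,x_k$ are the coordinate points and $x_l=(1:1:1)$. Let $\theta$ be the quadratic involution $(t_0:t_1:t_2)\mapsto(1/t_0:1/t_1:1/t_2)$. Keep $x_i,x_j,x_k$, and replace every other point by its image under $\theta$.

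A *word* is a finite sequence of such operations. It is *defined* at $x$ if neither $x$ nor any of its successive images has three collinear points. We use two properties of words.

(W1) Each operation is injective and commutes with $G$. Since the tuples with three collinear points have density $O(1/q)$, a fixed word is defined on a $G$-invariant set of density $1-O(1/q)$. On that set it is injective and commutes with $G$.

(W2) Suppose all indices in a word belong to a set $I$. Then the composite of the involutions $\theta$ depends only on the points indexed by $I$. It induces an isomorphism from the blowing up of these points to the blowing up of the corresponding points of the image tuple. This isomorphism takes each remaining point to the corresponding point of the image tuple.

**Lemma III.5.** *For every $\epsilon>0$ there is a finite list of words in the indices $1,\dots,18$, independent of $q$, with the following property. For all but a proportion $\epsilon+o(1)$ of the tuples $y\in P^{18}$, some word in the list takes $y$ to a pair $(u,v)$ of good nine-tuples.*

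*Proof.* The Cremona transformation attached to a word in the indices $1,\dots,9$ takes the class of a line to a class $dh-\sum m_ie_i$. This class depends only on the word, and $\sum m_i=3d-3$. The three smallest $m_i$ sum to at most $d-1$, so a further operation based at those three points raises the degree. We thus obtain words $\omega_1,\omega_2,\dots$ whose transformations have strictly increasing degrees. Let $\omega_1',\omega_2',\dots$ be the same words in the indices $10,\dots,18$.

In the notation of Corollary II.5, put $M=M(\epsilon/2)$ and $M'=M(\epsilon/2M)$. Fix the first nine points of $y$ and apply that corollary to the last nine. We find that, outside a set of density $\epsilon/2+o(1)$, some $\omega_i(y)$ with $i\le M$ has a good second half.

Likewise, let $A$ be the set of $y'\in P^{18}$ for which no $\omega'_j(y')$ with $j\le M'$ has a good first half. It has density at most $\epsilon/2M+o(1)$. By (W1), the union of the sets $\omega_i^{-1}(A)$ for $i\le M$ has density at most $\epsilon/2+o(1)$.

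By (W2), $\omega_j'$ does not change the isomorphism class of the blowing up of the second half, so it leaves a good second half good. The words $\omega'_j\omega_i$, for $i\le M$ and $j\le M'$, therefore form the required list. ∎

*Proof of Theorem III.1.* We first prove the following statement.

$(*)$ Let $z,w_1,\dots,w_r$ be distinct points of $P$. For random $(y,z')\in P^{19}$, with probability $1-o(1)$ the surface $X_y$ has an automorphism fixing every $w_i$ and taking $z$ to $z'$. This holds uniformly in $z$ and the $w_i$.

Fix $\epsilon>0$. Take the list of words from Lemma III.5 and the set $\mathcal E$ from Lemma III.4. Let $\mathcal E'\subset P^{21}$ consist of the tuples at which some word in the list is undefined or has its value in $\mathcal E$. By (W1), $\mathcal E'$ is $G$-invariant of density $o(1)$.

Since $G$ is doubly transitive, the proportion of $(y,z')$ with $(y,z,z',w_i)\in\mathcal E'$ is the same for every pair $(z,w_i)$ of distinct points. It is therefore $o(1)$. So, with probability at least $1-\epsilon-o(1)$, none of the $r$ tuples $(y,z,z',w_i)$ is in $\mathcal E'$, and some word in the list takes $y$ to a pair $(u,v)$ of good tuples.

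By (W2), that word gives an isomorphism $\theta:X_y\to X_{(u,v)}$, and
$$(u,v,\theta z,\theta z',\theta w_i)\notin\mathcal E\quad\text{for every } i.$$
We apply Lemma III.4 and conjugate by $\theta$. As $\epsilon$ was arbitrary, $(*)$ follows. It holds a fortiori with fewer than $r$ fixed points.

Now suppose $w$ and $w'$ differ in only one place, where they have entries $z_1$ and $z_2$. Apply $(*)$ to $z_1$ and to $z_2$, with the same random $(y,z')$ and with the common entries as fixed points. Composing the first automorphism with the inverse of the second proves the theorem in this case.

In general, choose an $r$-tuple of distinct points disjoint from both $w$ and $w'$. Passing through it, we join $w$ to $w'$ by $2r$ changes of a single entry, and we compose the corresponding automorphisms. ∎

We can now prove the theorem stated in the Introduction.

*Proof of Theorem I.1.* Let $x,x'\in P^n$ be random. Pass from $x$ to $x'$ by replacing one entry at a time. With probability $1-o(1)$, all $2n$ points are distinct.

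At each step, call $y$ some $18$ of the $n-1$ entries which do not change, and condition on all the other entries. Theorem III.1, with $r=n-18$, gives with probability $1-o(1)$ an automorphism of $X_y$ carrying the remaining points of one tuple to those of the next. It lifts to an isomorphism between the two blowings up at $n$ points.

Hence $X_x\cong X_{x'}$ with probability $1-o(1)$. Choose $x'$ for which the conditional probability of this event is largest, and put $S_{n,q}=X_{x'}$. This proves (a).

For (b), let $w'\in P^{n-18}$ be random. With probability $1-o(1)$, uniformly in $w$, we have $X_{(y,w)}\cong X_{(y,w')}$ by Theorem III.1, and $X_{(y,w')}\cong S_{n,q}$ by (a). ∎

*Proof of Corollary III.3.* Let $p$ be the characteristic, and let $R_m$ be the blowing up of $\mathbf P^2$ at the $m^2$ points with $t_0^m=t_1^m=t_2^m$. The Main Theorem of [CDB] states that, whenever $dm=p^e-1$, the surface $R_m$ contains a smooth rational curve of self-intersection $d(3-m)-1$. There are infinitely many such $d$.

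Since $q\equiv1\pmod m$, the $m^2$ points are rational. Include them in a tuple $w$ of $n-18$ distinct points. By Theorem I.1(b), $S_{n,q}$ is a blowing up of $R_m$ for large $q$. Proper transforms of smooth rational curves are smooth and rational, and their self-intersections do not increase. Now apply Theorem I.1(a). ∎

**Remark III.6.** Theorem I.1 is consistent with the use of random points over a finite field to test conjectures about general points. For a fixed class $dh-\sum m_ie_i$, the dimension of the linear system takes its generic value for all but a proportion $O(1/q)$ of the tuples. The special curves on $S_{n,q}$ are present for almost every tuple, but their degrees in the given plane tend to infinity with $q$.

Some lower bound on $n$ is also needed. Theorem I.1(a) is false for $5\le n\le8$, because the Weyl group is then finite and the points have moduli. It is false for $n=9$, because the $j$-invariant of the anticanonical curve depends only on the surface. We expect it to hold for all $n\ge10$. The number $19$ enters through Lemma II.6, which requires one set of nine points to be moved by all of $G$ while the other stays in place.
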